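\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\congs}{cong}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\iso}{iso}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\mincut}{mincut}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
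\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Optimal Tree Sparsifiers,\\ and Nearly Optimal Ones in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{tree flow-sparsifier} of quality $\alpha$ is a single tree that predicts, within a factor of $\alpha$, the congestion needed to route any multi-commodity demand in a graph. It is in particular a \emph{tree cut-sparsifier} of the same quality.

We show that every undirected capacitated graph on $n$ vertices has a tree flow-sparsifier of quality $O(\log n)$, and that one can be found in randomized polynomial time. This is optimal. The best previous bound was $O(\log^2 n)$, even for existence. For polynomially bounded capacities we also construct a tree flow-sparsifier of quality $O(\log n\log\log n)$ in near-linear time. This improves the bounds of [Agassy, Dorfman, and Kaplan, ICALP 2026] by a factor of $\log n$ for cuts and $\log^2 n$ for flows.

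Both constructions rest on one charging scheme, in which an edge pays for its congestion by ending up in smaller clusters. The fast construction combines this scheme with a variant of the cut-matching game in which labels coalesce. The optimal one combines it with correlated sampling from product distributions.
\end{abstract}

\section{Introduction}

Let $G=(V,E,c)$ be an undirected capacitated graph with $n$ vertices and $m$ edges, and let $T$ be a capacitated tree whose leaves are the vertices of $G$. The tree is a \emph{cut-sparsifier} of quality $\alpha$ if, for every $S\subseteq V$, the cheapest way to separate $S$ from $V\setminus S$ in $T$ costs between $1$ and $\alpha$ times the capacity of that cut in $G$. It is a \emph{flow-sparsifier} of quality $\alpha$ if every multi-commodity demand $D$ satisfies
\[
\congs_T(D)\le \congs_G(D)\le \alpha\cdot\congs_T(D),
\]
where $\congs$ is the minimum congestion of a routing. A flow-sparsifier is a cut-sparsifier of the same quality. The converse holds with the loss of the flow-cut gap, which is $O(\log n)$~\cite{AR98,LLR95}. The cuts of $G$ defined by the edges of $T$ form a \emph{congestion-approximator}, the main ingredient of fast approximate maximum flow algorithms~\cite{She13,Pen16}.

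R\"acke~\cite{Rac02} showed that tree flow-sparsifiers of quality $O(\log^3 n)$ exist. Polynomial constructions followed~\cite{BKR03,HHR03}, the better of which has quality $O(\log^2 n\log\log n)$. For cuts, R\"acke and Shah~\cite{RS14} obtained $O(\log n\log\log n)$ existentially and $O(\log^{1.5}n\log\log n)$ in polynomial time. Hajiaghayi~\cite{Haj26} recently improved these two bounds to $O(\log n)$ and $O(\log n\sqrt{\log\log n})$. There is a lower bound of $\Omega(\log n)$ for flows~\cite{MMVW97}, and it holds already for cuts~\cite{HMR25,Haj26}.

Near-linear time constructions have been further from the lower bound. The first had quality $O(\log^4 n)$~\cite{RST14,Pen16}. Agassy, Dorfman, and Kaplan~\cite{ADK26}, and independently Henzinger, M\"unk, and R\"acke~\cite{HMR25}, reached $O(\log^2 n\log\log n)$ for cuts and $O(\log^3 n\log\log n)$ for flows. The latter authors then obtained cut quality $O(\log^{1.5}n\log\log n/\sqrt\kappa)$ in time $\tilde O(m+n^{1+\kappa})$~\cite{HMR26}.\footnote{Throughout, $\tilde O$ hides factors polylogarithmic in $n$.} With $\kappa=\log\log n/\log n$, this saves a factor of $\sqrt{\log\log n}$ in near-linear time.

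We determine the optimal quality for flows, and come within $O(\log\log n)$ of it in near-linear time.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected graph with $n$ vertices, $m$ edges, and capacities in $[1,U]$.
\begin{enumerate}
\item If $U\le n^{O(1)}$, a tree flow-sparsifier of $G$ of quality $O(\log n\log\log n)$ can be computed with high probability in $\tilde O(m)$ time.
\item For every $U$, a tree flow-sparsifier of $G$ of quality $O(\log n)$ exists, and can be computed in expected time polynomial in $n$ and $\log U$.
\end{enumerate}
Each tree is also a cut-sparsifier of the stated quality, and gives a congestion-approximator of that quality consisting of fewer than $2n$ laminar cuts.
\end{theorem}

Table~\ref{tab} compares these bounds with earlier ones. Bansal, Jambulapati, and Saranurak~\cite{BJS26} conjectured that flow quality $\log^{1+o(1)}n$ is achievable in polynomial time, and either part of the theorem confirms this (the first for polynomially bounded capacities). The second part also answers the question of~\cite{Haj26} whether cut quality $O(\log n)$ is achievable in polynomial time. We do not obtain quality $O(\log n)$ and near-linear time simultaneously; that remains open.

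\begin{table}[ht]
\centering
\begin{tabular}{llll}
\hline
 & Previous, cuts & Previous, flows & This paper, both\\
\hline
Existence & $\log n$~\cite{Haj26} & $\log^2 n$ & $\log n$\\
Polynomial time & $\log n\sqrt{\log\log n}$~\cite{Haj26} & $\log^2 n\sqrt{\log\log n}$ & $\log n$\\
Near-linear time & $\log^2 n\sqrt{\log\log n}$~\cite{HMR26} & $\log^3 n\sqrt{\log\log n}$ & $\log n\log\log n$\\
\hline
\end{tabular}
\caption{Quality of a single tree, up to constant factors. The previous flow bounds follow from the cut bounds and the flow-cut gap.}\label{tab}
\end{table}

\subsection{Techniques}

\noindent\textbf{Paying for Congestion with Depth.}
A hierarchy with logarithmically many levels cannot afford to lose the flow-cut gap at each level. We allow an edge to carry congestion about $k$ at a level only if its endpoints are then placed in clusters that are $2^k$ times smaller. These charges telescope. The smaller clusters need not be created at once. If they are too expensive, we give their boundary edges small fractional weights, let the weights grow geometrically, and cut an edge when its weight reaches $1$.

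\smallskip
\noindent\textbf{A Coalescing Game.}
To certify that a cluster mixes well, we give its vertices labels and let the labels overwrite each other along single-commodity flows. The process ends with one dominant label unless it gets stuck. If it gets stuck with about $2^k$ labels, isolating cuts turn the labels into a partition with about $2^k$ parts. Its cost is proportional to $k$, which is what the charging scheme can pay for.

\smallskip
\noindent\textbf{Sampling from Product Distributions.}
For the optimal bound, each vertex holds a distribution over labels. We smooth these distributions along the edges, and then partition the vertices according to $M$ independent labels. This reduces the remaining information in proportion to $1/M$, while the capacity of the cut grows only as $\sqrt M$. The difference turns a sum of $\log\log n$ equal terms into a geometric series.

\subsection{Further Background}

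Telescoping the logarithms of cluster sizes along the hierarchy goes back to~\cite{HHR03,RS14}. As in~\cite{Rac08}, we analyze congestion through dual metrics. As in~\cite{ADK26,HMR25}, we use the fair cuts of Li, Nanongkai, Panigrahi, and Saranurak~\cite{LNPS23} to move new boundary edges to old ones. Our game is a voter-model analogue of the cut-matching game~\cite{KRV09}, for which an entropy potential was used in~\cite{KKOV07}.

The optimal construction borrows three further ideas. The first is the correlated sampling of Kleinberg and Tardos~\cite{KT02}. The second is the $\sqrt M$ growth of Hellinger distance under products, which was used for rounding in the study of parallel repetition~\cite{Raz11,BHHRRS08}. The third is the pinning argument, by which conditioning on samples removes correlation~\cite{Mon08,RT12}. We also cluster a spreading metric around a net, following~\cite{CKR01,BKS24,BJS26}.

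\subsection{Related Work}

R\"acke~\cite{Rac08} achieved quality $O(\log n)$ with a convex combination of trees. Theorem~\ref{thm:main} shows that one tree is as good, up to a constant. For flow-expander decomposition, a related one-level problem, the loss of the flow-cut gap was first avoided in~\cite{BJS26}, and Anand~\cite{Ana26} improved the overhead to $O(\log n\log\log n)$ in polynomial time. Vaughn~\cite{Vau26} gave a faster construction of trees of cut quality $O(\log^2n\log\log n)$.

\paragraph{Recent Work.}
The closest result in quality is that of Hajiaghayi~\cite{Haj26}. His existence proof minimizes a potential over binary trees. His algorithms also discount edges between very small parts, and his randomized algorithm uses relative entropy to round a semidefinite program. That work concerns cuts only and does not aim at near-linear time. Our proofs do not rely on it.

\section{Overview of Our Results and Techniques}

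Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:contrib} reduces Theorem~\ref{thm:main} to three statements, and Section~\ref{sec:certify} explains how we certify the quality of a tree. Section~\ref{sec:outline} outlines the two constructions.

\subsection{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$ unless written $\ln$. We put $L=\lceil\log n\rceil$ and fix
\[
\epsilon=10^{-4},\qquad \eta=\epsilon/22,\qquad \xi=\eta^2 .
\]
Constants in $O(\cdot)$ may depend on these. The symbol $n$ always refers to the input graph, also in running times and failure probabilities of subroutines. We assume that $G$ is simple and connected, since components can be treated separately. We also assume that $n$ exceeds a large constant.\footnote{Otherwise the singletons and the fundamental cuts of a maximum spanning tree give constant quality.} Running times count arithmetic operations.

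A \emph{measure} is a nonnegative function on vertices, extended additively to sets. We write $\capa(A)$ for the capacity of the edges leaving $A$ in the graph under discussion. For a partition $\cP$ of a vertex set, $\cP(v)$ is the part containing $v$, and $\cut(\cP)$ is the capacity of the edges joining different parts.

By a \emph{metric} we mean a pseudometric. Given a metric $d$, we write $d(e)=d(u,v)$ for $e=uv$, and $\len(Q)=\sum_{e\subseteq Q}c_e\,d(e)$.

A \emph{hierarchical tree} is a rooted tree of vertex sets, called \emph{clusters}. The root is $V$, the children of a cluster partition it, and the leaves are the singletons. The edge above $S$ has capacity $\capa_G(S)$. Suppressing nodes with one child leaves fewer than $2n$ nodes. A hierarchical tree that is a flow-sparsifier is a cut-sparsifier of the same quality (see~\cite{ADK26}), so we consider only flows.

\subsection{Our Contribution}\label{sec:contrib}

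Both constructions repeatedly solve the following one-level problem. An \emph{instance} is a graph $H$ on a set $S$ with $2\le|S|\le n$, together with a positive measure $w$ on $S$. All capacities and all values of $w$ must be within a factor $n^{O(1)}$ of $w(S)$. For a partition $\cP$ of $S$, the \emph{depth} of $v$ is
\[
\dep_{\cP}(v)=\log\bigl(|S|/|\cP(v)|\bigr).
\]

\begin{definition}[Certified Split]\label{def:split}
Let $J=O(\log\log n)$, $\alpha_0\ge1$, and $\alpha_1,\dots,\alpha_J\ge0$ depend only on $n$. A \emph{certified split} of an instance consists of partitions $\cQ,\Pi_1,\dots,\Pi_J$ of $S$ and a set $W\subseteq S$ with the following properties.
\begin{enumerate}
\item[(C1)] $\cut(\cQ)\le\epsilon w(S)$, $\;w(S\setminus W)\le\epsilon w(S)$, and $\cut(\Pi_j)\le16^jw(S)$ for all $j$.
\item[(C2)] For every metric $d$ on $S$ there are points $z_Q\in S$ such that
\[
\sum_{Q\in\cQ}\ \sum_{v\in Q\cap W}w(v)\,d(v,z_Q)\le\sum_{e\in E(H)}b_e\,c_e\,d(e).
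\]
\end{enumerate}
Here $b_{uv}=\min\{b(u),b(v)\}$ and
\[
b(v)=\alpha_0\bigl(1+\dep_{\cQ}(v)\bigr)+\sum_{j=1}^J\alpha_j\dep_{\Pi_j}(v).
\]
The \emph{overhead} of the split is $\alpha_0+\sum_{j\ge1}j\alpha_j$.
\end{definition}

Property (C2) says, in dual form, that most of $w$ mixes within the parts of $\cQ$ with congestion $b_e$ on each edge $e$. The partition $\cQ$ is cheap enough to be cut immediately. The partition $\Pi_j$ will be cut after a delay of $O(j)$ levels.

\begin{theorem}\label{thm:charge}
Given an algorithm for certified splits of overhead $\alpha\le n^{O(1)}$, we can construct a hierarchical tree flow-sparsifier of quality $O(\alpha\log n)$. The construction has $O(\log(nU))$ levels. Each level computes one split and two fair cuts in each of a family of disjoint subgraphs of $G$, and does near-linear additional work.
\end{theorem}

\begin{theorem}\label{thm:fast}
A certified split of overhead $O(\log\log n)$ can be computed with high probability in near-linear time.
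\end{theorem}

\begin{theorem}\label{thm:opt}
A certified split of overhead $O(1)$ can be computed in expected polynomial time.
\end{theorem}

These three statements imply Theorem~\ref{thm:main}. For its second part we use exact minimum cuts as the fair cuts, so the output is always correct.

\subsection{Certifying a Tree Flow-Sparsifier}\label{sec:certify}

\begin{claim}\label{clm:centers}
Let $T$ be a hierarchical tree. Suppose that for every metric $d$ on $V$ we can choose a \emph{center} $z_S\in V$ for each node $S$, with center $v$ at the leaf $\{v\}$, so that
\[
\sum_{S\text{ not the root}}\capa_G(S)\,d\bigl(z_S,z_{\mathrm{parent}(S)}\bigr)\le\alpha\len(V).
\]
Then $T$ is a flow-sparsifier of quality $\alpha$.
\end{claim}

\begin{proof}
The load on the tree edge above $S$ is the demand separated by $S$. Hence $\congs_T(D)\le\congs_G(D)$. Now suppose $\congs_T(D)\le1$. Bound $d(u,v)$ by the sum of the distances between consecutive centers on the tree path from $u$ to $v$. This gives $\sum_{u,v}D(u,v)d(u,v)\le\alpha\len(V)$ for every metric $d$. By linear programming duality, $\congs_G(D)\le\alpha$.
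\end{proof}

\subsection{The Two Constructions}\label{sec:outline}

A split is computed in two phases. The \emph{seeding phase} divides $S$ into regions and gives each region a rank $K$. Roughly, the measure in a region of rank $K$ can be moved to $2^{O(K)}$ labels with congestion $O(K)$. The partitions $\Pi_j$ give every vertex of the region enough depth to pay for this congestion.

The \emph{linking phase} then cuts each region recursively. Each step cuts a small fraction of the measure and mixes a proportionally larger fraction. The congestion of a step is paid for by the average depth that the step creates. A vertex may fall behind this average, but the rank covers the shortfall for almost all of the measure.

Section~\ref{sec:tools} collects the tools we use. Section~\ref{sec:charge} proves Theorem~\ref{thm:charge}, and Section~\ref{sec:link} describes the linking phase, which is common to both constructions. Sections~\ref{sec:fast} and~\ref{sec:opt} prove Theorems~\ref{thm:fast} and~\ref{thm:opt}.

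\section{Additional Preliminaries}\label{sec:tools}

\subsection{Flows and Cuts}

\begin{theorem}\label{thm:tools}
In an undirected graph with polynomially bounded capacities, each of the following can be computed with high probability in near-linear time.
\begin{enumerate}
\item[(a)] \cite{She13,Pen16} For any constant $\delta>0$, a flow that routes a given single-commodity demand with congestion at most $1+\delta$ times the optimum. In particular, an approximate maximum flow.
\item[(b)] \cite{LNPS23} For $\beta\ge1+1/L^{O(1)}$, a \emph{$\beta$-fair} cut between a source and a sink. This is a cut such that some feasible flow sends at least $c_e/\beta$ forward across every cut edge $e$.
\item[(c)] \cite{LNPS23} (see also~\cite{HLRW24}) Given terminals, pairwise disjoint sets, one for each terminal. Each set contains its terminal and no other, and its boundary is at most twice the minimum possible.
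\item[(d)] \cite{RST14,Pen16} A hierarchical tree flow-sparsifier of quality $O(\log^4n)$.
\end{enumerate}
\end{theorem}

With dynamic trees~\cite{ST83} we can also, in near-linear time, cancel the cycles of a flow and list the endpoints and values of a path decomposition.

\begin{theorem}[Lov\'asz~\cite{Lov76}, Cherkassky~\cite{Che77}]\label{thm:LC}
In an undirected capacitated graph with terminals, let $\iso(a)$ be the value of a minimum cut separating terminal $a$ from all the others. There is a feasible multi-commodity flow between distinct terminals in which the paths with endpoint $a$ have total value $\iso(a)$, for all $a$ simultaneously.
\end{theorem}

We use fair cuts in the following form. Here $c(v,A)$ is the capacity between $v$ and $A$.

\begin{lemma}\label{lem:fair}
Given a graph $H$, measures $s$ (sources) and $t$ (sinks), and $\beta$ as above, one fair cut computation gives a set $A$ with the following properties.
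\begin{enumerate}
\item[(i)] There is a flow in $H[\bar A]$ with congestion $\beta$ in which each $v$ sends $s(v)+c(v,A)$ and receives at most $\beta t(v)$.
\item[(ii)] There is a flow in $H[A]$ with congestion $\beta$ in which each $v$ sends $t(v)+c(v,\bar A)$ and receives at most $\beta s(v)$. In particular, $t(A)+\capa(A)\le\beta s(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Join a new source and a new sink to each $v$ with capacities $s(v)$ and $t(v)$. Let $A$ consist of the original vertices on the source side of a $\beta$-fair cut. Every path of the witnessing flow crosses the cut exactly once. Scale the paths through each cut edge, by a factor of at most $\beta$, so that they saturate it. Their suffixes give (i), and their reversed prefixes give (ii).
\end{proof}

Unless stated otherwise, $\beta=2$. The next fact follows by summing along flow paths.

\begin{fact}\label{fact:transport}
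Suppose a flow with load at most $\ell_e$ on each edge sends $s(v)$ from each $v$ and delivers at most $t(v)$ to each $v$. Let $r(v)=d(v,z)$ for some point $z$. Then $\sum_vs(v)r(v)\le\sum_vt(v)r(v)+\sum_e\ell_e\,d(e)$.
\end{fact}

\subsection{Channels}\label{sec:channels}

Given an instance $(H,w)$, define $\mu(v)=w(v)+w(S)/|S|$. Then $\mu(S)=2w(S)$, and every nonempty $Q\subseteq S$ satisfies
\begin{equation}\label{eq:mudepth}
\log\frac{\mu(S)}{\mu(Q)}\le1+\log\frac{|S|}{|Q|}.
\end{equation}
A \emph{channel} $p$ assigns to each vertex $v$ a probability distribution $p_v$ on a finite set of \emph{labels}. A \emph{placement} maps each label $a$ to a point $\zeta_a\in S$. For a metric and a placement, put
\[
\dist_p(v)=\sum_ap_v(a)\,d(v,\zeta_a),\qquad \cost_p(Q)=\sum_{v\in Q}\mu(v)\dist_p(v).
\]
A \emph{labeling} is a channel in which every $p_v$ is a point mass. If $\|p_u-p_v\|_1\le1$, then $\sum_a\min\{p_u(a),p_v(a)\}\ge1/2$. The triangle inequality then gives
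\begin{equation}\label{eq:overlap}
d(u,v)\le2\bigl(\dist_p(u)+\dist_p(v)\bigr).
\end{equation}

We write $\KL$ for relative entropy with natural logarithms, and $\He(p,q)=\|\sqrt p-\sqrt q\|_2$ for Hellinger distance. We use the standard inequalities
\[
\He(p,q)^2\le\|p-q\|_1\le2\He(p,q),\qquad
\He(p^{\otimes k},q^{\otimes k})\le\sqrt k\,\He(p,q),\qquad
\|p-q\|_1^2\le2\KL(p\|q).
\]

\section{The Charging Scheme}\label{sec:charge}

In this section we prove Theorem~\ref{thm:charge}.

\subsection{Construction of the Tree}

We maintain a weight $x_e\in(0,1]$ on each edge, initially $x_e=1/(n^2c_e)$. An edge is \emph{open} if $x_e<1$ and \emph{closed} otherwise. Weights only increase, and the current clusters are the connected components of the open edges. Put $w(v)=\sum_{e\ni v}c_ex_e$. Every edge leaving a cluster $S$ is closed, so $\capa_G(S)\le w(S)$. We maintain the invariant
\begin{equation}\label{eq:inv}
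c_ex_e\ge\frac{\epsilon\,w(S)}{2n^2}\qquad\text{for every open edge $e$ in a cluster $S$.}
\end{equation}
It holds initially because $w(V)\le1$.

Consider a cluster $S$ that is not a singleton. Let $H$ consist of its open edges, with capacities $\tilde c_e=\min\{c_e,\,n\,w(S)\}$. By~\eqref{eq:inv}, $(H,w)$ is an instance. All cuts made below have capacity less than $n\,w(S)$ in $H$, so their edges satisfy $\tilde c_e=c_e$. We process $S$ as follows.

\begin{enumerate}
\item Compute a certified split. For each edge $e$ of $H$, define the proposed increase
\[
\Delta_e=\epsilon x_e+\frac{\epsilon\,w(S)}{n^2c_e}+\one[\cQ\text{ cuts }e]+\epsilon\sum_{j=1}^J32^{-j}\,\one[\Pi_j\text{ cuts }e].
\]
Let $s(v)=\sum_{e\ni v}c_e\Delta_e$, summed over the edges of $H$.
\item Call $Q\in\cQ$ \emph{healthy} if $w(Q\setminus W)+s(Q)\le w(Q\cap W)/16$. Let $g(v)=w(v)$ if $v\in W$ and $v$ lies in a healthy part. Otherwise let $g(v)=0$.
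\item Apply Lemma~\ref{lem:fair} to $H$ with capacities $b_e\tilde c_e$, sources $s$, and sinks $g/240$. Call the resulting set $A$. For $v\notin A$, put $t(v)=\tilde c(v,A)$.
\item Let $H'$ be $H[S\setminus A]$ without the edges cut by $\cQ$. Apply Lemma~\ref{lem:fair} to $H'$ with capacities $\tilde c_e$, sources $t$, and sinks $g/16$. Call the resulting set $B$. Let $y(v)$ be the capacity of the edges of $H'$ at $v$ that have exactly one endpoint in $B$.
\item Close the edges counted by $t$ or $y$. Leave the weights inside $A$ unchanged. For every other edge of $H$, replace $x_e$ by $\min\{1,x_e+\Delta_e\}$. The children of $S$ are the new components of open edges.
\end{enumerate}

Write $w'$ for the new measure. Each child lies in $A$, in a set $Q\cap B$, or in a set $Q^+=Q\setminus(A\cup B)$, where $Q\in\cQ$. The step from $S$ to a child is \emph{idle} if the child lies in $A$, and \emph{active} otherwise.

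\begin{claim}\label{clm:mass}
We have $w'(A)\le w(S)/2$ and $w'(S)\le2w(S)$, and~\eqref{eq:inv} is maintained. On any downward path of non-singleton clusters, the number of idle steps exceeds the number of active steps by at most $O(\log n)$.
\end{claim}

\begin{proof}
By (C1), $s(S)\le6\epsilon w(S)$. By the definition of a healthy part,
\[
w(S)-g(S)\le(1+16\cdot7)\,\epsilon w(S)=113\epsilon w(S).
\]
Lemma~\ref{lem:fair}(ii) gives $g(A)/240+\capa_H(A)\le12\epsilon w(S)$. Hence
\[
w'(A)\le w(A)+\capa_H(A)\le(113+2880)\,\epsilon w(S)\le w(S)/2.
\]
The same lemma gives $y(S\setminus A)\le4t(B)\le48\epsilon w(S)$. Therefore $w'(S)\le(1+6\epsilon+24\epsilon+48\epsilon)w(S)\le2w(S)$. The invariant survives an idle step because the measure of the cluster decreases. It survives an active step because of the second term of $\Delta_e$.

For the last assertion, take an open edge $e$ in the last cluster of the path. The ratio $w(S)/(c_ex_e)$ stays in $[1,2n^2/\epsilon]$ along the path. An idle step at least halves it, and an active step at most doubles it.
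\end{proof}

An active step multiplies the weight of every edge that remains open by at least $1+\epsilon$. Thus the tree has height $O(\log(nU))$.

\subsection{Proof of Theorem~\ref{thm:charge}}

Fix a metric $d$ on $V$. We choose centers from the root down, starting from an arbitrary center. For a cluster $S$, with the measure $w$ that it has when it is created, let
\[
\Phi(S)=\sum_{v\in S}w(v)\,d(v,z_S),\qquad
\cC(S)=\sum_{e\in E(H)}\tilde c_e\,d(e)+\sum_{e\in E(H):\,e\cap A=\emptyset}b_e\tilde c_e\,d(e).
\]

\begin{lemma}\label{lem:potential}
For any $z_S$, the centers of the children $S'$ of $S$ can be chosen so that
\[
\sum_{S'}\Bigl(\Phi(S')+\tfrac15\capa_G(S')\,d(z_{S'},z_S)\Bigr)\le\Phi(S)+120\,\cC(S).
\]
\end{lemma}

We first use the lemma to prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:charge}]
Sum Lemma~\ref{lem:potential} over the tree, and then move the center of each leaf $\{v\}$ to $v$. This move increases the sum in Claim~\ref{clm:centers} by at most $\Phi(\{v\})$. So that sum is at most $5\Phi(V)+600\sum_S\cC(S)$. Since $w(V)\le1$ and all capacities are at least $1$, we have $\Phi(V)\le\len(V)$. It remains to show that the coefficient of $c_ed(e)$ in $\sum_S\cC(S)$ is $O(\alpha\log n)$ for each edge $e=uv$.

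The clusters in which $e$ is open form a path. By Claim~\ref{clm:mass}, in the $i$th cluster from its end we have $x_e\le(1+\epsilon)^{-i/2+O(\log n)}$. By~\eqref{eq:inv}, $\tilde c_e/c_e\le\min\{1,2n^3x_e/\epsilon\}$. Hence the ratios $\tilde c_e/c_e$ sum to $O(\log n)$ along the path. This handles the first sum in $\cC$ and the constant term $\alpha_0$ in $b(u)$.

The depth terms in $b(u)$ are charged only at active steps on the path to the leaf $\{u\}$. Let $n_1\ge n_2\ge\cdots$ be the sizes of the clusters at which these steps begin, and put $n_i=1$ after the last one. The child produced by the $i$th active step lies in a part of $\cQ$. Thus $\dep_{\cQ}(u)\le\log(n_i/n_{i+1})$ at this step.

In that child, every edge cut by $\Pi_j$ has weight at least $\epsilon32^{-j}$. After $O(j)$ further active steps, all these edges are closed, and the current cluster lies in a part of $\Pi_j$. Thus $\dep_{\Pi_j}(u)\le\log(n_i/n_{i+k_j})$ for some $k_j=O(j)$ that does not depend on $i$. Summing over $i$, the depth terms contribute at most $(\alpha_0+\sum_jk_j\alpha_j)\log n=O(\alpha\log n)$.
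\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
Put $r(v)=d(v,z_S)$ and $\cC=\cC(S)$. For a function $f$, write $\ip{f}=\sum_{v\in S\setminus A}f(v)r(v)$. Let $\Xi=\ip{g}/240+\cC$.

\smallskip\noindent\emph{The new measure.}
For $v\notin A$, let $t_b(v)\ge t(v)$ be the sum of $b_e\tilde c_e$ over the edges from $v$ to $A$. Apply Fact~\ref{fact:transport} to flow (i) of the first fair cut and to flow (ii) of the second. We obtain
\begin{equation}\label{eq:twoflows}
\ip{s}+\ip{t_b}\le2\Xi,\qquad \tfrac1{16}\ip{g\one_B}+\ip{y\one_B}\le2\ip{t}+2\cC\le6\Xi .
\end{equation}
The values of $r$ at the two ends of an edge $e$ differ by at most $d(e)$. Therefore
\[
\sum_{v\in S}\bigl(w'(v)-w(v)\bigr)r(v)\le\ip{s}+\bigl(2\ip{t}+\cC\bigr)+\bigl(2\ip{y\one_B}+\cC\bigr)\le18\Xi .
\]
So if every child keeps the center $z_S$, the left side of the lemma is at most $\Phi(S)+18\Xi$.

\smallskip\noindent\emph{New centers.}
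Let $\pi(v)=z_S$ for $v\in A$ and $\pi(v)=v$ otherwise. Apply (C2) to the metric $d(\pi(\cdot),\pi(\cdot))$. It gives points $\zeta_Q\in V$ such that the numbers $\Gamma_Q=\sum_{v\in Q}g(v)\,d(\pi(v),\zeta_Q)$ satisfy
\[
\sum_Q\Gamma_Q\le\cC+\ip{t_b}\le3\Xi .
\]
For each healthy $Q$, give all children in $Q^+$ the center $\zeta_Q$. Put $D_Q=d(\zeta_Q,z_S)$. By the triangle inequality, $g(Q)D_Q\le\Gamma_Q+\ip{g\one_Q}$.

Flow (i) of the second fair cut stays inside the sets $Q^+$, so $(t+y)(Q^+)\le g(Q)/8$. Since $Q$ is healthy,
\[
(w'-g)(Q^+)\le w(Q\setminus W)+s(Q)+(t+y)(Q^+)\le g(Q)/4 .
\]
Changing the center therefore increases the potentials of these children by at most
\[
\Gamma_Q-\ip{g\one_Q}+\ip{g\one_{Q\cap B}}+\tfrac14g(Q)D_Q .
\]
The terms for their tree edges total at most $\frac15w'(Q^+)D_Q\le\frac14g(Q)D_Q$. The combined change is at most $\frac32\Gamma_Q-\frac12\ip{g\one_Q}+\ip{g\one_{Q\cap B}}$.

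Sum over the healthy parts and use~\eqref{eq:twoflows}. The left side of the lemma is at most
\[
\Phi(S)+(18+4.5+96)\,\Xi-\tfrac12\ip{g}\le\Phi(S)+120\,\cC. \qedhere
\]
\end{proof}

\section{The Linking Phase}\label{sec:link}

From now on we work in one instance $(H,w)$, with capacities $c_e$ and with $\mu$ as in Section~\ref{sec:channels}. A parameter $\Lambda\ge1$ measures the loss. It will be about $\log\log n$ in Section~\ref{sec:fast} and $1$ in Section~\ref{sec:opt}.

\begin{definition}[Seeding]
A \emph{seeding} with loss $\Lambda$ consists of a partition $\mathcal R$ of $S$ into \emph{regions}, a \emph{rank} $K\ge1$ for each region, and a channel $p^0$ on $S$. Writing $K(v)$ for the rank of the region of $v$, we require the following.
\begin{enumerate}
\item[(R1)] $\cut(\mathcal R)\le8\eta\mu(S)$.
\item[(R2)] For every metric there is a placement with
\[
\cost_{p^0}(S)\le O(\Lambda)\sum_{e=uv}\min\{K(u),K(v)\}\,c_e\,d(e).
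\]
\end{enumerate}
\end{definition}

Let $Q$ be a subset of a region of rank $K$. The \emph{truncated entropy} of a partition $\cP$ of $Q$ is
\[
\Ent(\cP)=\sum_{P\in\cP}\frac{\mu(P)}{\mu(Q)}\min\Bigl\{K,\ \log\frac{\mu(Q)}{\mu(P)}\Bigr\}.
\]

\begin{definition}[Linking Step]
A \emph{linking step} on $Q$ with loss $\Lambda$ returns a \emph{rate} $\phi\in[0,1]$, a partition $\cP$ of $Q$, and a set $W_Q\subseteq Q$. Its \emph{price} is $k=K$ if $\phi=1$, and $k=\Ent(\cP)$ otherwise. We require the following.
\begin{enumerate}
\item[(L1)] $\cut(\cP)\le\eta(\phi+1/n)\mu(Q)$. If $\phi<1$, every part has measure at most $(1-\xi)\mu(Q)$.
\item[(L2)] If $\phi>0$, then $\mu(Q\setminus W_Q)\le\eta\mu(Q)$, and there is a channel $p$ on $Q$ with two properties. First, $\|p_u-p_v\|_1\le1$ whenever $u,v\in W_Q$ lie in the same part. Second, for every metric and placement,
\[
\cost_p(Q)\le\cost_{p^0}(Q)+O(\Lambda k/\phi)\len(Q).
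\]
\end{enumerate}
\end{definition}

The channel $p$ in (L2) is used only in the analysis.

\begin{theorem}\label{thm:link}
Suppose we have a seeding and an algorithm for linking steps, both with loss $\Lambda$. Then $O(\log n)$ rounds of linking steps on disjoint sets produce $\cQ$ and $W$ with $\cut(\cQ)\le\epsilon w(S)$ and $w(S\setminus W)\le\epsilon w(S)$. They satisfy the inequality in (C2) with
\[
b(v)=O(\Lambda)\bigl(K(v)+\dep_{\cQ}(v)\bigr).
\]
\end{theorem}

\begin{proof}
We process each region $R$, of rank $K$, recursively. At a node $Q$ of the recursion, let $\phi^*$ and $k^*$ be the sums of the rates and of the prices of its proper ancestors.
\begin{itemize}
\item If $\phi^*\ge1$, then $Q$ is a \emph{finished} leaf.
\item Otherwise, if $k^*>2\log(\mu(R)/\mu(Q))+2K\ln(1/\eta)$, then $Q$ is an \emph{abandoned} leaf.
\item Otherwise, perform a linking step on $Q$, with rate $\phi_Q$ and price $k_Q$, and recurse on its parts.
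\end{itemize}
By (L1) the depth is $O(\log n)$. The rates on a root-to-leaf path sum to at most $2$, so the steps cut capacity at most $3\eta\mu(R)$ in total. Let $\cQ$ consist of the leaves of all regions. Together with (R1), we get $\cut(\cQ)\le11\eta\mu(S)=\epsilon w(S)$.

\smallskip\noindent\emph{Little measure is abandoned.}
Follow a vertex of $R$ drawn proportionally to $\mu$, until it reaches a leaf or a step of rate $1$. When it passes from $Q$ to a part $P$, put $\chi=\min\{K,\log(\mu(Q)/\mu(P))\}$. Given $Q$, we have $\Ex\chi=k_Q$. Since $e^{-x}\le1-x/2$ on $[0,1]$, it follows that $\Ex e^{-\chi/K}\le e^{-k_Q/(2K)}$.

Hence $\exp\bigl(\sum(k_Q/2-\chi)/K\bigr)$, with the sum over the steps taken so far, is a nonnegative supermartingale starting at $1$. At an abandoned leaf it exceeds $1/\eta$. So the abandoned leaves have measure at most $\eta\mu(R)$.

Put $v$ in $W$ if its leaf is finished and the steps with $v\in Q\setminus W_Q$ have total rate at most $1/4$. We have $\sum_Q\phi_Q\,\mu(Q\setminus W_Q)\le2\eta\mu(R)$, so the second condition fails on measure at most $8\eta\mu(R)$. Thus $w(S\setminus W)\le9\eta\mu(S)\le\epsilon w(S)$.

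\smallskip\noindent\emph{Centers.}
Fix a metric, and the placement given by (R2). Let $p^Q$ be the channel of the step at $Q$. Put
\[
a(v)=\sum_{Q\ni v}\phi_Q\dist_{p^Q}(v),
\]
where the sum is over steps of positive rate. If $u,v\in W$ lie in the same leaf, then the ancestors with $u,v\in W_Q$ have total rate at least $1/2$. By~\eqref{eq:overlap}, $d(u,v)\le4(a(u)+a(v))$. As the center of a leaf that meets $W$, choose its vertex of $W$ with the smallest value of $a$. Every $v\in W$ is then within distance $8a(v)$ of its center. By (L2),
\[
\sum_{v\in S}\mu(v)a(v)\le2\cost_{p^0}(S)+O(\Lambda)\sum_Qk_Q\len(Q).
\]
The last step on the path to the leaf of $v$ was performed at a node that was not abandoned, and its price is at most $K(v)$. By~\eqref{eq:mudepth}, the prices on this path therefore sum to $O(K(v)+\dep_{\cQ}(v))$. Applying this bound to either endpoint of an edge, and using (R2) and $w\le\mu$, completes the proof.
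\end{proof}

\section{A Near-Linear Time Construction}\label{sec:fast}

In this section $\Lambda=\lceil\log L\rceil$. Theorem~\ref{thm:fast} follows from two lemmas.

\begin{lemma}\label{lem:fastseed}
With high probability, in near-linear time, we can compute a seeding with loss $\Lambda$ and a partition $\Pi$ of $S$ such that:
\begin{enumerate}
\item $\cut(\Pi)\le L^{O(1)}w(S)$, and $\Lambda K(v)\le\Lambda+\dep_\Pi(v)$ for every $v$;
\item on a region of rank $K$, the channel $p^0$ is given explicitly and uses at most $4^{K\Lambda}$ labels.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:faststep}
For this seeding, a linking step with loss $\Lambda$ on $Q$ can be performed with high probability in time near-linear in the size of $H[Q]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Apply Theorem~\ref{thm:link}. It gives $b(v)=O(\Lambda)(1+\dep_{\cQ}(v))+O(1)\dep_\Pi(v)$. Take $\Pi_j=\Pi$ for a fixed $j=O(\Lambda)$ large enough for (C1), and let the other deferred partitions be trivial. Then $\alpha_0=O(\Lambda)$ and $\alpha_j=O(1)$, and all other coefficients are zero. The overhead is $O(\Lambda)$.
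\end{proof}

\subsection{The Seeding Phase}

Here we can afford polylogarithmic losses, so we use a known tree sparsifier as a black box. The following consequence of Theorem~\ref{thm:tools}(d) is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:hubs}
Given $F\subseteq S$ and a measure $\nu$ on $F$, we can compute with high probability in near-linear time a partition $\cX$ of $F$ with $\cut(\cX)\le L^{O(1)}\nu(F)$ and the following property. For every metric there are points $\zeta_X\in X$ such that
\[
\sum_{X\in\cX}\sum_{v\in X}\nu(v)\,d(v,\zeta_X)\le\len(F)/L.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:fastseed}]
Start with $F=S$, and run stages $K=1,2,4,\dots$ until $F$ is empty. Stage $K$ sets $Y=F$ and performs the following round $2K$ times, stopping early if $Y$ is empty.
\begin{enumerate}
\item Let $\nu$ be uniform on $Y$, with total measure $2^{\Lambda+1}\mu(S)$. Compute $\cX$ by Lemma~\ref{lem:hubs}. Remove from $Y$ every vertex whose part has at most $4^{-K\Lambda}|S|$ vertices.
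\item Apply Lemma~\ref{lem:fair} to $H[F]$ with capacities multiplied by $K\Lambda/\eta$, sources $\mu$, and sinks $\nu\one_Y$. Let $A$ be the result. Make $F\setminus A$ a region of rank $K$ if it is nonempty. Then set $F=A$ and $Y=Y\cap A$.
\end{enumerate}
Two vertices lie in the same part of $\Pi$ if they lie in the same region and no partition $\cX$ separates them.

By Lemma~\ref{lem:fair}(ii), a round cuts capacity at most $2\eta\mu(S)/(K\Lambda)$ between regions. It also gives $\nu(Y\cap A)\le2\mu(S)$, so $|Y|$ shrinks by a factor of at least $2^\Lambda$. Thus $|Y|\le4^{-K\Lambda}|S|$ at the end of the stage. The set $Y$ is a union of parts of $\Pi$, and every vertex of $F\setminus Y$ was in a small part of some $\cX$. Consequently, every vertex that survives stage $K$ has $\dep_\Pi(v)\ge2K\Lambda$.

This proves $\Lambda K(v)\le\Lambda+\dep_\Pi(v)$. It also shows that all ranks are at most $L$, so there are at most $\Lambda+1$ stages and $4L$ rounds. Each stage cuts at most $4\eta\mu(S)/\Lambda$ between regions, which gives (R1). The bound on $\cut(\Pi)$ follows from Lemma~\ref{lem:hubs}.

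Consider the region $R$ created in some round. By Lemma~\ref{lem:fair}(i), there is a flow in $H[R]$ with congestion $O(K\Lambda)$ in which each $v$ sends $\mu(v)$, and only vertices $v'\in Y$ receive flow, each at most $O(\nu(v'))$. We compute such a flow by Theorem~\ref{thm:tools}(a), using an auxiliary sink, and decompose it into paths.

The labels of $R$ are the parts of this round's partition $\cX$ that have more than $4^{-K\Lambda}|S|$ vertices. Let $p^0_v(X)$ be the fraction of the flow from $v$ that ends in $X$. With the placement from Lemma~\ref{lem:hubs},
\[
\cost_{p^0}(R)\le O(K\Lambda)\len(R)+O(1/L)\len(S).
\]
Summing over the at most $4L$ regions gives (R2).
\end{proof}

\subsection{The Coalescing Game}

\begin{lemma}\label{lem:game}
Let $z_0$ be a labeling of $Q$ with at most $2^{h_0}$ labels, where $h_0=O(\log n)$. Let $\gamma_0,\dots,\gamma_{h_0}$ lie between $n^{-O(1)}$ and $n^{O(1)}$. A randomized near-linear time algorithm returns a labeling $z$ and a partition $\cP$ of $Q$. The partition consists of \emph{peeled} parts $Z$, each with a level $h_Z$, and at most one \emph{leftover} part. The following hold.
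\begin{enumerate}
\item[(a)] Every peeled part has $\mu(Z)\le2^{1-h_Z}\mu(Q)$, and $z$ is constant on $Z$ outside a set of measure at most $\xi\mu(Q)$. Moreover, $\cut(\cP)\le\sum_Z\mu(Z)/\gamma_{h_Z}$.
\item[(b)] The leftover part has expected measure at most $\xi\mu(Q)$.
\item[(c)] For every metric and placement, $\Ex\cost_z(Q)\le\cost_{z_0}(Q)+O\bigl(\sum_h\gamma_h\bigr)\len(Q)$.
\end{enumerate}
\end{lemma}

The game maintains a set $N\subseteq Q$ of vertices in play. Let $V_a$ be the set of vertices of $N$ with label $a$, and let $\mu_a=\mu(V_a)$. The \emph{network at level $h$} is $H[N]$ with capacities multiplied by $\gamma_h$, together with a terminal for each label $a$ present in $N$. This terminal is joined to every $v\in V_a$ with capacity $\mu(v)$. Define $\iso(a)$ in this network as in Theorem~\ref{thm:LC}. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:match}
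Let $\omega_a\ge0$ be weights whose nonzero values have polynomially bounded ratio. In near-linear time we can compute a random sparse symmetric function $f(u,v)\ge0$ on pairs of $N$ with different labels, such that:
\begin{enumerate}
\item $\sum_uf(u,v)\le\mu(v)$ for all $v$, and the demand $f$ on unordered pairs is routable in $H[N]$ with congestion $\gamma_h$;
\item the numbers $f_a=\sum_{v\in V_a}\sum_uf(u,v)$ satisfy $\Ex\sum_a\omega_af_a=\Omega\bigl(\sum_a\omega_a\iso(a)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:game}]
Scale $\mu$ and the capacities so that $\mu(Q)=1$. Start with $N=Q$. For each $h=h_0,\dots,0$, play a sufficiently large constant number of the following rounds.

By Theorem~\ref{thm:tools}(c), compute disjoint sets $Z_a\subseteq N$ with
\[
\gamma_h\capa_{H[N]}(Z_a)+\mu(Z_a\triangle V_a)\le2\iso(a).
\]
If only one label is present, take $Z_a=N$. Call $a$ \emph{stuck} if the left side is at most $\xi\mu_a$, and \emph{light} if $\mu_a\le2^{-h}$. Let $\Psi=\sum_a\sqrt{\mu_a}$, and let $\Psi_\ell$ be the contribution of the light labels. There are two cases.
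\begin{itemize}
\item \emph{Peeling.} Suppose the stuck light labels contribute at least $\Psi_\ell/2$. For each of them, remove $Z_a$ from $N$ and make it a peeled part of level $h$. The labels on $Z_a$ never change again.
\item \emph{Exchange.} Otherwise, apply Lemma~\ref{lem:match} with $\omega_a=1/\sqrt{\mu_a}$ for the light labels that are not stuck, and $\omega_a=0$ for the rest. Give each label an independent uniform sign. Each $v$ with a negative label picks at most one vertex, choosing $u$ with probability $f(u,v)/\mu(v)$. It adopts the label of $u$ if that label is positive.
\end{itemize}
The final set $N$ is the leftover part.

A peeled set has $\mu(Z_a\triangle V_a)\le\xi\mu_a$, and its boundary within $N$ is at most $\xi\mu_a/\gamma_h\le\mu(Z_a)/\gamma_h$. This proves (a).

In an exchange, $v$ copies from $u$ with probability $f(u,v)/(4\mu(v))$. If their labels are $a'$ and $a$ respectively, the pair contributes
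\[
\tfrac14f(u,v)\bigl[d(v,\zeta_a)-d(v,\zeta_{a'})+d(u,\zeta_{a'})-d(u,\zeta_a)\bigr]\le\tfrac12f(u,v)\,d(u,v)
\]
to the expected change in cost. Since $f$ is routable, the total is at most $\gamma_h\len(Q)/2$. This proves (c).

For (b), we show that a round decreases $\Psi$ by at least $\beta\Psi_\ell$ in expectation, for a constant $\beta>0$. Peeling reduces $\mu_a$ to at most $\xi\mu_a$ for every peeled label, and increases no $\mu_a$. So the claim holds in this case.

In an exchange, given $f$ and the sign of $a$, the new measure of $a$ has mean $\mu_a\pm f_a/2$. Use concavity and the inequality $\frac12(\sqrt{1+x}+\sqrt{1-x})\le1-x^2/8$. The expected decrease of $\Psi$ is at least
\[
\frac1{32}\,\Ex\sum_a\sqrt{\mu_a}\,\Bigl(\frac{f_a}{\mu_a}\Bigr)^2
\ \ge\ \frac{\bigl(\Ex\sum_a\omega_af_a\bigr)^2}{32\sum_{a:\,\omega_a>0}\sqrt{\mu_a}},
\]
by the Cauchy--Schwarz and Jensen inequalities. A label with $\omega_a>0$ has $\iso(a)\ge\xi\mu_a/2$, and these labels contribute at least $\Psi_\ell/2$ to $\Psi$. By Lemma~\ref{lem:match}, the decrease is $\Omega(\xi^2\Psi_\ell)$.\footnote{We check the feasibility of each computed flow and the disjointness and values of the sets $Z_a$, and skip the round if a check fails. A failing subroutine then cannot violate (a) or (c), and affects only the constant $\beta$.}

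Labels that are not light contribute at most $2^{h/2}$ to $\Psi$, and there are none when $h=0$. Choose the number $r$ of rounds per level so that $(1-\beta)^r\le\xi/4$. Initially $\Psi\le2^{h_0/2}$. If $\Ex\Psi\le4\cdot2^{h/2}$ before level $h\ge1$, then after it
\[
\Ex\Psi\le(\xi+1)2^{h/2}\le4\cdot2^{(h-1)/2}.
\]
After level $0$ we get $\Ex\Psi\le\xi$. Since $\mu(N)\le\Psi$, this proves (b).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:faststep}}

Let $Q$ lie in a region of rank $K$. A \emph{trial} with parameter $\lambda$ draws $z_0(v)$ from $p^0_v$ for each $v\in Q$, and plays the game with
\[
h_0=2K\Lambda,\qquad \gamma_h=\frac1{\lambda\min\{h+1,K\}}.
\]
Since $K\le L$, we have $\sum_h\gamma_h=O(\Lambda/\lambda)$. The trial \emph{splits} if every part of $\cP$ has measure at most $(1-\xi)\mu(Q)$. In that case $\Ent(\cP)\ge\xi$. Lemma~\ref{lem:game}(a) gives $h_Z+1\le2+\log(\mu(Q)/\mu(Z))$, and hence
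\begin{equation}\label{eq:trialcut}
\cut(\cP)\le\lambda\bigl(\Ent(\cP)+2\bigr)\mu(Q)\le3\lambda\Ent(\cP)\mu(Q)/\xi .
\end{equation}

Run $O(\log n)$ independent trials for each $\lambda\in\{2^{-2L},\dots,1/2,1\}$. If none splits, put $\phi=1$ and $\lambda'=1$. Otherwise, let $\lambda$ be the least parameter for which some trial splits, and let $\cP$ be the partition of that trial.
\begin{itemize}
\item If $\lambda=2^{-2L}$, return $\cP$ with rate $0$. Then (L1) follows from~\eqref{eq:trialcut}, and (L2) is vacuous.
\item Otherwise put $\phi=\min\{1,\,3\lambda\Ent(\cP)/(\xi\eta)\}$ and $\lambda'=\lambda/2$.
\end{itemize}
We return the partition $\cP$ if $\phi<1$, and the trivial partition $\{Q\}$ if $\phi=1$. In both cases (L1) holds and $1/\lambda'=O(k/\phi)$, where $k$ is the price.

Let $p_v$ be the distribution of the final label of $v$ in a fresh trial with parameter $\lambda'$. Lemma~\ref{lem:game}(c) gives the cost bound in (L2). It remains to find $W_Q$.

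With high probability, $\lambda'$ is a parameter for which a trial splits with probability at most $\xi$. The leftover part holds more than half of the measure with probability at most $2\xi$. Outside these two events, some peeled part has measure greater than $(1-\xi)\mu(Q)$. One label then holds at least $(1-2\xi)\mu(Q)$. So the expected measure outside the heaviest label is at most $5\xi\mu(Q)$.

Run $O(\log n)$ more trials with parameter $\lambda'$. Let $W_Q$ consist of the vertices that receive the heaviest label in at least $80\%$ of them. With high probability, the true probability of this event is at least $0.75$ for every vertex of $W_Q$, and at most $0.85$ for every other vertex. Thus $\mu(Q\setminus W_Q)\le34\xi\mu(Q)\le\eta\mu(Q)$. Any two vertices of $W_Q$ receive the same label with probability at least $1/2$, so $\|p_u-p_v\|_1\le1$. This proves (L2). \qed

\section{An Optimal Tree Sparsifier}\label{sec:opt}

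Section~\ref{sec:fast} loses $\log\log n$ in two places. The partition $\Pi$ is delayed by $\Theta(\log\log n)$ levels, and the sum $\sum_h\gamma_h$ is harmonic. We now remove both losses. The labels are the vertices of $S$, and $q_0$ denotes the uniform distribution on $S$.

\begin{lemma}\label{lem:optseed}
In expected polynomial time we can compute a seeding with loss $1$ and partitions $\Pi_1,\dots,\Pi_J$, where $J=\lceil\log L\rceil$, such that $\cut(\Pi_j)\le16^jw(S)$ for all $j$, and every $v$ satisfies
\[
p^0_v\le2\cdot4^{K(v)}q_0,\qquad K(v)\le L,\qquad K(v)\le1+\sum_{j=1}^J2^{1-j}\dep_{\Pi_j}(v).
\]
\end{lemma}

\begin{lemma}\label{lem:optstep}
For this seeding, a linking step with loss $1$ can be performed in expected polynomial time.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Theorem~\ref{thm:link} gives a certified split with $\alpha_0=O(1)$ and $\alpha_j=O(2^{-j})$. Its overhead is $O(1)$.
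\end{proof}

\subsection{The Seeding Phase}

\begin{proof}[Proof of Lemma~\ref{lem:optseed}]
Start with $F_1=S$ and $\mu_1=\mu$, and run stages $K=1,2,4,\dots$ while $F_K\ne\emptyset$. Stage $K$ computes a multi-commodity flow in $H[F_K]$, in which $f_K(v,a)$ units travel from $v$ to $a$. We allow $a=v$. The flow maximizes its total value $|f_K|$ subject to
\begin{equation}\label{eq:LP}
\sum_af_K(v,a)\le\mu_K(v),\qquad f_K(v,a)\le\frac{4^K\mu_K(v)}{|S|},\qquad\text{congestion at most }K/\eta .
\end{equation}
This linear program has a polynomial size formulation. Put $\mu_{2K}(v)=\mu_K(v)-\sum_af_K(v,a)$. Then $\sum_K|f_K|\le\mu(S)$.

\smallskip\noindent\emph{Regions.}
Let $\theta_v$, $\theta_{va}$, and $\ell_e$ be optimal dual variables for the three types of constraints. Every path $P$ from $v$ to $a$ satisfies $\theta_v+\theta_{va}+\ell(P)\ge1$, with equality if it carries flow. Edges with $\ell_e>0$ are saturated, and flow paths have length at most $1$. Therefore
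\begin{equation}\label{eq:dualvol}
\sum_ec_e\ell_e\le\eta|f_K|/K .
\end{equation}
Consider closed balls in the shortest path distance of $H[F_K]$ under $\ell$. Let $\rho(v)$ be the least $r$ with $|\Ball(v,r)|\ge4^{-K}|S|$, or $1$ if there is no such $r\le1$. Then $|\rho(u)-\rho(v)|\le\ell_{uv}$ on every edge.

If $\mu_{2K}(v)>0$, then $\theta_v=0$. The second constraint in~\eqref{eq:LP} is then tight for every $a$ at distance less than $1$ from $v$. There are thus fewer than $4^{-K}|S|$ such vertices $a$, and $\rho(v)=1$.

By averaging and~\eqref{eq:dualvol}, some $r\in[1/2,1)$ gives a set $F_{2K}=\{v:\rho(v)>r\}$ whose boundary in $H[F_K]$ is at most $2\eta|f_K|/K$. Make $F_K\setminus F_{2K}$ a region of rank $K$. All the measure of this region has been routed. The process ends once $4^K\ge|S|$, so all ranks are at most $L$. The total boundary is at most $2\eta\mu(S)$, which gives (R1).

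Define $p^0_v(a)=\sum_Kf_K(v,a)/\mu(v)$. By~\eqref{eq:LP}, $p^0_v\le2\cdot4^{K(v)}q_0$. With the placement $\zeta_a=a$,
\[
\cost_{p^0}(S)\le\sum_K\frac K\eta\len(F_K)\le\frac2\eta\sum_{e=uv}\min\{K(u),K(v)\}\,c_e\,d(e).
\]
This is (R2).

\smallskip\noindent\emph{Deferred partitions.}
Let $R$ be the region of rank $K\ge2$, and use the lengths and balls of stage $K/2$. Put
\[
r_j=4\cdot8^{-j},\qquad s_j=2^{-2^{j-1}K}|S| .
\]
Every $v\in R$ has $|\Ball(v,r_1)|<s_1$. Its \emph{type} is the least $j\ge1$ with $|\Ball(v,r_{j+1})|\ge s_{j+1}$. A vertex of type $j$ has $1\le|\Ball(v,r_j)|<s_j$, so $j\le J$.

For each $j$, take a maximal set $N_j$ of type-$j$ vertices at pairwise distances greater than $2r_{j+1}$. Their balls of radius $r_{j+1}$ are disjoint, so $|N_j|\le2^{2^jK}$. Following~\cite{CKR01}, choose a random order on $N_j$ and a uniform radius $r\in[2r_{j+1},4r_{j+1}]$. Assign each vertex of $R$ to the first point of $N_j$ within distance $r$. The unassigned vertices form one more part.

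Every vertex of type $j$ is assigned, and its part has fewer than $s_j$ vertices because $r\le r_j$. Now fix an edge $e$. The $i$th closest point of $N_j$ to $e$ can be the first to separate its endpoints only if it precedes all closer points and $r$ lies in an interval of length at most $\ell_e$. So $e$ is cut with probability at most
\[
\frac{(1+\ln|N_j|)\,\ell_e}{2r_{j+1}}\le16^jK\ell_e .
\]

Let $\Pi_j$ be the union of these partitions over all regions, leaving the region of rank $1$ whole. By~\eqref{eq:dualvol}, $\Ex\cut(\Pi_j)\le(2\cdot16^j+2)\eta\mu(S)$. Resample until $\cut(\Pi_j)\le16^jw(S)$. A vertex of type $j$ has $\dep_{\Pi_j}(v)\ge2^{j-1}K(v)$, which proves the last inequality of the lemma.
\end{proof}

\subsection{The Refinement Phase}

Fix a subset $Q$ of a region of rank $K$. Scale $\mu$ and the capacities so that $\mu(Q)=1$. Call a set \emph{small} if its measure is at most $2^{-K}$.

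\begin{lemma}\label{lem:refine}
For $\phi\in[2^{-L},1]$, we can compute in expected polynomial time a partition $\cP$ of $Q$, a set $W'\subseteq Q$, and a channel $p$ on $Q$ such that:
\begin{enumerate}
\item[(a)] $\cut(\cP)\le\eta\phi/3$;
\item[(b)] the vertices that are neither in $W'$ nor in a small part have measure at most $\eta/2$;
\item[(c)] $\|p_u-p_v\|_1\le1$ whenever $u,v\in W'$ lie in the same part;
\item[(d)] $\cost_p(Q)\le\cost_{p^0}(Q)+O(K/\phi)\len(Q)$ for every metric and placement.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:optstep}]
Apply Lemma~\ref{lem:refine} for each $\phi\in\{2^{-L},\dots,1/2,1\}$. Call a run \emph{deep} if its small parts have total measure at least $\eta/2$. The partition of a deep run, and every refinement of it, has truncated entropy at least $\eta K/2$. It also has no part of measure greater than $1-\eta/2\le1-\xi$. In a run that is not deep, $\mu(Q\setminus W')\le\eta$.

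If the run at $1$ is not deep, return its partition and its set $W'$ with rate $1$. Otherwise, if the run at $2^{-L}$ is deep, return its partition with rate $0$. In the remaining case there is a $\phi$ whose run is not deep while the run at $2\phi$ is deep. Return the rate $\phi$, the common refinement of these two partitions, and the set $W'$ of the run at $\phi$. The refinement cuts capacity at most $\eta\phi$, and its price is at least $\eta K/2$. In all three cases (L1) and (L2) follow from Lemma~\ref{lem:refine}.
\end{proof}

We turn to Lemma~\ref{lem:refine}. Let $\kappa=\kappa_0K$, where the constant $\kappa_0\ge3$ is large enough that $e^\kappa\ge10^4\kappa/\eta$. We maintain a partition $\cP$ and a channel $p$ with $p_v\le e^\kappa q_0$ for all $v$. Parts that are not small are \emph{live}. Each live part $P$ has a reference distribution $q_P$ of full support. Put
\[
I=\sum_{P\text{ live}}\ \sum_{v\in P}\mu(v)\KL(p_v\|q_P),\qquad
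\mathcal H=\sum_{P\text{ live}}\ \sum_{e=uv\subseteq P}c_e\He(p_u,p_v).
\]
We alternate between two operations. The first makes $\mathcal H$ small, and the second makes $I$ small.

\begin{lemma}[Smoothing]\label{lem:smooth}
Suppose $I\le\beta$, and $\beta,\tau$ lie between $n^{-O(1)}$ and $n^{O(1)}$. In polynomial time we can modify $p$ so that $\mathcal H\le2\beta/\tau$. The bound $p_v\le e^\kappa q_0$ is preserved. For every metric and placement, $\cost_p(Q)$ increases by at most $3\tau\len(Q)$.
\end{lemma}

\begin{lemma}[Sampling]\label{lem:sample}
Let $M$ be an integer with $2\le M\le e^\kappa$ and $M\le n^{O(1)}$. In expected polynomial time we can randomly refine the live parts and choose new reference distributions, without changing $p$. The newly cut capacity is at most $2\sqrt M\,\mathcal H$ in expectation, and the new value of $I$ is at most $11\kappa/M$ in expectation.
\end{lemma}

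\begin{proof}[Proof of Lemma~\ref{lem:refine}]
Start with $\cP=\{Q\}$, $p=p^0$, and reference distribution $q_0$. Put
\[
\beta_i=33\kappa\,16^{-i},\qquad \tau=10^4\kappa/(\eta\phi).
\]
Initially $I\le\kappa\le\beta_0$. We run rounds $i=0,1,\dots$ as long as $\beta_i>\eta/16$, and ensure that $I\le\beta_i$ before round $i$.

Round $i$ applies Lemma~\ref{lem:smooth} with parameters $\beta_i$ and $2^{-i}\tau$. It then applies Lemma~\ref{lem:sample} with $M=16^{i+1}$. This is permitted because $M<8448\kappa/\eta\le e^\kappa$. The expected newly cut capacity is at most
\[
2\cdot4^{i+1}\cdot\frac{2\beta_i}{2^{-i}\tau}=\frac{528\,\kappa}{2^i\,\tau}.
\]
Repeat the sampling until both the newly cut capacity and $I$ are at most three times their bounds in expectation. Each attempt succeeds with probability at least $1/3$. We then have $I\le33\kappa/M=\beta_{i+1}$.

The total cut is at most $3168\kappa/\tau\le\eta\phi/3$, and the cost increases by at most $6\tau\len(Q)$. This proves (a) and (d). At the end, $I\le\eta/16$. Let $W'$ consist of the vertices $v$ in live parts $P$ with $\KL(p_v\|q_P)\le1/8$. Markov's inequality gives (b). Every $v\in W'$ has $\|p_v-q_P\|_1\le1/2$, which gives (c).
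\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
For an edge $uv$ inside a live part, an \emph{exchange of size $\delta$} replaces $p_u$ and $p_v$ by
\[
p_u^\delta=p_u+\frac\delta{\mu(u)}(p_v-p_u),\qquad p_v^\delta=p_v+\frac\delta{\mu(v)}(p_u-p_v).
\]
We use only sizes with $\delta/\mu(u)+\delta/\mu(v)<1$. The new distributions are convex combinations of the old ones, so the upper bound on $p$ is preserved. The cost increases by at most $\delta\|p_u-p_v\|_1\,d(u,v)$.

The difference $p^\delta_u-p^\delta_v$ equals $p_u-p_v$ times a factor in $(0,1]$. Using $(x-y)\ln(x/y)\ge4(\sqrt x-\sqrt y)^2$, we obtain
\begin{equation}\label{eq:dissipate}
\frac{dI}{d\delta}=-\sum_a\bigl(p_u(a)-p_v(a)\bigr)\ln\frac{p_u^\delta(a)}{p_v^\delta(a)}\le-4\He(p^\delta_u,p^\delta_v)^2 .
\end{equation}

Let $C$ be the total capacity of $H[Q]$; if $C=0$ there is nothing to do. Put
\[
\sigma=\frac{\beta}{\tau C},\qquad \theta=\frac{\sigma^3\min_v\mu(v)}{32\,C}.
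\]
While $\mathcal H>2\beta/\tau$, perform the following \emph{sweep}. Record $h_e=\He(p_u,p_v)$ for every edge $e=uv$ inside a live part. Then, on each such edge with $h_e\ge\sigma$ in turn, perform an exchange of size $\theta c_e/h_e$.

A sweep occurs only if $\sigma<1$, so these sizes are admissible. During a sweep, each $p_v$ moves by at most $\sigma^2/16$ in $\ell_1$, and hence by at most $\sigma/4$ in Hellinger distance. The distance across each edge that we use therefore stays in $[h_e/2,3h_e/2]$.

By~\eqref{eq:dissipate}, the exchange on $e$ decreases $I$ by at least $\theta c_eh_e$. It increases the cost by at most $3\theta c_ed(e)$. The skipped edges contribute at most $\sigma C=\beta/\tau$ to $\mathcal H$, so a sweep decreases $I$ by more than $\theta\beta/\tau$. Thus there are at most $\tau/\theta\le n^{O(1)}$ sweeps, and the total increase in cost is at most $3\tau\len(Q)$.
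\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
We treat each live part $P$ separately. For a finite sequence $y$ of labels, put
\[
p_v(y)=\prod_ip_v(y_i),\qquad \bar p(y)=\sum_{v\in P}\frac{\mu(v)}{\mu(P)}\,p_v(y).
\]
When $\bar p(y)>0$, define a distribution on labels by
\[
q_y(a)=\Bigl(1-\frac1M\Bigr)\frac{\bar p(ya)}{\bar p(y)}+\frac{q_0(a)}M .
\]
Note that $p_v\le Me^\kappa q_y\le e^{2\kappa}q_y$.

\smallskip\noindent\emph{The partition.}
Choose $k$ uniformly from $\{0,\dots,M-1\}$, and let $\Gamma=\mu(P)/\min_{v\in P}\mu(v)$. Repeat the following until all of $P$ is assigned. Draw a sequence $y$ of length $k$ from $\bar p$, and draw $t$ uniformly from $[0,\Gamma\bar p(y)]$. The unassigned vertices with $p_v(y)\ge t$, if there are any, form a new part with reference distribution $q_y$.

Since $p_v\le\Gamma\bar p$, the pair $(y,t)$ has constant density $1/\Gamma$ on the set $\{(y,t):t\le p_v(y)\}$, for each $v$. So a draw captures $v$ with probability $1/\Gamma$, and the expected running time is polynomial. The first pair $(Y,t)$ that captures $v$ has $Y\sim p_v^{\otimes k}$, and $t$ is uniform on $[0,p_v(Y)]$ given $Y$.

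Vertices $u$ and $v$ are separated only if the first draw that captures either of them misses the other. This has probability at most
\[
\|p_u^{\otimes k}-p_v^{\otimes k}\|_1\le2\sqrt M\,\He(p_u,p_v),
\]
which proves the bound on the cut. Also, by Markov's inequality, the part created by $(y,t)$ has measure at most $\bar p(y)/t$.

\smallskip\noindent\emph{The remaining information.}
Fix $v$. Extend $Y$ to an infinite sequence $Y_1,Y_2,\dots$ of independent labels from $p_v$, independent of $k$. Put
\[
X_j=\sum_{i=1}^j\ln\frac{p_v(Y_i)}{q_{Y_{<i}}(Y_i)},\qquad D_j=\KL(p_v\|q_{Y_{\le j}}).
\]
The increment $X_{j+1}-X_j$ is at most $2\kappa$ and has conditional mean $D_j\le2\kappa$. Let $T$ be the first $j$ with $X_j\ge5\kappa$. Then
\[
\Ex\bigl[D_k\one[k<T]\bigr]=\frac1M\,\Ex X_{\min\{T,M\}}\le\frac{7\kappa}M .
\]

We claim that when $T\le k$, the new part of $v$ is almost always small. The process $e^{-X_j}$ is a nonnegative supermartingale. So the probability that $T\le k$ and $X_k<4\kappa$ is at most $e^{-\kappa}$. The probability that $t<e^{-\kappa}p_v(Y_{\le k})$ is also $e^{-\kappa}$. Suppose that $T\le k$ and neither event occurs. Since
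\[
\prod_{i=1}^kq_{Y_{<i}}(Y_i)\ge\Bigl(1-\frac1M\Bigr)^k\bar p(Y_{\le k})\ge\frac{\bar p(Y_{\le k})}e,
\]
we have $p_v(Y_{\le k})\ge e^{4\kappa-1}\bar p(Y_{\le k})$. The part of $v$ then has measure at most $\bar p(Y_{\le k})/t\le e^{1-3\kappa}\le2^{-K}$, so it is small.

It follows that
\[
\Ex\bigl[D_k\one[\text{the part of $v$ is live}]\bigr]\le\frac{7\kappa}M+2\kappa\cdot2e^{-\kappa}\le\frac{11\kappa}M .
\]
Multiplying by $\mu(v)$ and summing over $v$ proves the lemma.
\end{proof}

\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:hubs}]
We may treat each component of $H[F]$ separately. Compute a hierarchical tree of quality $q=O(\log^4n)$, and scan it from the leaves up. Delete the edge above a node if its capacity is less than $2qL$ times the $\nu$-measure of the leaves still attached below it. Each leaf is charged at most once, so the deleted edges have total capacity at most $2qL\,\nu(F)$.

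Let $\cX$ consist of the nonempty leaf sets of the remaining components. A graph edge between different parts crosses the cut of some deleted tree edge. Hence $\cut(\cX)\le2qL\,\nu(F)$.

In each part $X$ with $\nu(X)>0$, place demand $\nu(u)\nu(v)/\nu(X)$ on every ordered pair. The load on a remaining tree edge is at most twice the measure attached below it. So this demand has congestion at most $1/(qL)$ in the tree, and at most $1/L$ in $H[F]$. For every metric, its total length is therefore at most $\len(F)/L$. Finally, choose $\zeta_X\in X$ to minimize $\sum_{v\in X}\nu(v)d(v,\zeta_X)$. The minimum is at most the average over $\zeta_X$ drawn proportionally to $\nu$, and this average is the length of the demand in $X$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Put each terminal in a set $X$ independently with probability $1/2$, and merge the other terminals into a sink $\tau$. If there is no sink, or if all weights are zero, return $f=0$. Scale the weights so that the largest is $1$. For $i=1,\dots,q$, let $X_i=\{a\in X:\omega_a\ge2^{-i}\}$, where $q=O(\log n)$ is large enough to include every positive weight. By Theorem~\ref{thm:LC},
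\begin{equation}\label{eq:LCbound}
\Ex\mincut(X_i,\tau)\ge\frac14\sum_{a:\,\omega_a\ge2^{-i}}\iso(a).
\end{equation}

We construct one supply vector that is good for all the sets $X_i$ at once. For each $i$, compute a feasible flow from $X_i$ to $\tau$ of value at least $\mincut(X_i,\tau)/2$. Let $s_i$ be one quarter of its vector of supplies, and write $|s_i|$ for the total.\footnote{We can compute a slightly better flow and discard paths from sources with polynomially negligible supply. All numbers then remain polynomially bounded.} Then $|s_i|\ge\mincut(X_i,\tau)/8$, and $4s_i(A)\le\capa(A)$ for every set $A$ that avoids $\tau$.

Put $b_0=0$ and $\beta=1+1/q$. For $i=1,\dots,q$, apply Lemma~\ref{lem:fair} with this $\beta$, sources $b_{i-1}+s_i$, and a single sink at $\tau$. Give the sink capacity more than twice the total supply, so that the resulting set $A_i$ avoids $\tau$. Define
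\[
b_i=b_{i-1}+s_i\one_{\bar A_i}.
\]
By part (ii) of that lemma, $4s_i(A_i)\le\capa(A_i)\le2b_{i-1}(A_i)+2s_i(A_i)$. Hence $s_i(A_i)\le b_{i-1}(A_i)$, and so $|b_i|\ge|s_i|$. Also, $b_i$ is supported on $X_i$.

We claim that $b_i$ can be routed to $\tau$ with congestion $\beta^i$. Inside $A_i$ we have $b_i=b_{i-1}$. Send this supply along the paths of the previous routing until they first leave $A_i$. Each $v\notin A_i$ receives at most $\beta^{i-1}c(v,A_i)$. Outside $A_i$, use flow (i) of Lemma~\ref{lem:fair}, scaled by at most $\beta^{i-1}$. It carries both these arrivals and the remaining supply. This proves the claim by induction.

Thus $b=b_q$ is routable with congestion less than $3$, and $b(X_i)\ge\mincut(X_i,\tau)/8$ for every $i$. Each weight $\omega_a$ is within a factor of $2$ of $\sum_{i\le q}2^{-i}\one[\omega_a\ge2^{-i}]$. So~\eqref{eq:LCbound} gives
\[
\Ex\sum_a\omega_ab(a)=\Omega\Bigl(\sum_a\omega_a\iso(a)\Bigr).
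\]

By Theorem~\ref{thm:tools}(a), compute a feasible flow that routes $b/6$ to $\tau$, and cancel its cycles. Break the flow at every terminal, and decompose it into paths. Since the flow is acyclic, each path joins two distinct terminals. Removing its first and last edges leaves a path in $H[N]$ between vertices with different labels.

Let $f(u,v)$ be the total value of these paths with endpoints $u$ and $v$. The capacities of the terminal edges give $\sum_uf(u,v)\le\mu(v)$. The capacities of the other edges give congestion $\gamma_h$ in $H[N]$. Finally, $f_a\ge b(a)/6$ for every $a$, which proves the second assertion.
\end{proof}

\end{document}
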